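\documentclass[a4paper,10pt]{article}
\usepackage[margin=75pt]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ct}[1]{\langle #1\rangle}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}\ }
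\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\col}{col}

\title{Farey Points with a Fixed Denominator for Thin Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
The generalized Farey sequence of a thin group is known to equidistribute when all denominators up to a given height are taken together. We remove this average for finitely generated subgroups of the modular group with a cusp and critical exponent $\delta>3/4$. For almost every admissible $q$ we count the Farey points of denominator exactly $q$, and show that they equidistribute. For $2/3<\delta\le 3/4$ we prove equidistribution with the denominators confined to almost any interval of length $Q^{1-\delta+\eps}$. The main tool is a mean square estimate for exponential sums over continuants. It also lowers the dimension needed in the positive proportion theorem for Zaremba's problem from $0.7748\ldots$ to $3/4$.

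\medskip\noindent
{\sc Key words and phrases:} Farey Sequence; Thin Groups; Equidistribution; Continued Fractions; Circle Method; Patterson-Sullivan Theory.
\end{abstract}

\section{Introduction}

The classical Farey sequence of height $Q$ is the union, over $q<Q$, of the sets
\[
\{p/q\in[0,1):\gcd(p,q)=1\}.
\]
Marklof \cite{Mar10} found the limiting distribution of this union when it is placed on an expanding horocycle. For the modular group each of the sets equidistributes by itself, as one sees from bounds for Kloosterman sums (see \cite{EMSS}). In this paper we prove such a statement for thin groups, where the points with a given denominator have no comparable algebraic description.

Let $G=\PSL(2,\R)$ and write
\[
n_-(x)=\sm1x01,\qquad \Phi^t=\sm{e^{t/2}}00{e^{-t/2}},\qquad \omega=\sm0{-1}10 .
\]
Throughout, $\Gamma<\PSL(2,\Z)$ is finitely generated and non-elementary, and the stabilizer of $\infty$ is generated by $n_-(h)$ for some $h\in\N$. The critical exponent $\delta$ of $\Gamma$ then lies in $(1/2,1]$. Put $\T=\R/h\Z$ and
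\begin{equation}
\cF(q):=\{p/q\in\Gamma\infty:\gcd(p,q)=1\}\subset\T .
\end{equation}
The union of the $\cF(q)$ for $q<Q$ is the \emph{generalized Farey sequence} introduced by Lutsko \cite{Lut}. If $r=\gamma\infty\in\cF(q)$ with $\gamma=\sm abcd\in\Gamma$, then the point $r^*:=\gamma^{-1}\infty=-d/c\in\T$ depends only on $r$. Multiplying on the left by $\gamma^{-1}$ gives
\begin{equation}\label{eq:dual}
\Gamma n_-(r)\Phi^{-t}=\Gamma n_-(r^*)\Phi^{t-2\log q}\omega .
\end{equation}
So the position of the Farey points on the expanding horocycle is governed by the pairs $(r,r^*)$.

The main theorem of \cite[Theorem 6.1]{Lut} gives the limiting distribution of the points $(r,\Gamma n_-(r)\Phi^{-t})$ as $r$ runs over all denominators $q<Q\asymp e^{t/2}$. Parkkonen and Paulin \cite{PP22} extended it to variable negative curvature and to trees. Both proofs rest on mixing, and both sum over $q$. The \textbf{main results of this paper} are the following.

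\begin{itemize}
\item \textbf{Equidistribution for a fixed denominator:} Let $\mu$ be the Patterson-Sullivan probability measure on $\T$. If $\delta>3/4$, then for every continuous $f$ on $\T^2$ (Theorem \ref{thm:main})
\[
\sum_{q\le Q}\Big|\sum_{r\in\cF(q)}f(r,r^*)-2\delta c_\Gamma\,\fS(q)\,q^{2\delta-1}\iint f\,d\mu\,d\mu\Big|=o(Q^{2\delta}).
\]
Here $c_\Gamma>0$ is a constant and $\fS$ is an explicit singular series. For these groups, the conclusion of \cite[Theorem 6.1]{Lut} is what remains when the absolute values are moved outside the sum. We deduce that $\cF(q)$ equidistributes for almost every admissible $q$, and that in Lutsko's theorem the denominators can be restricted to an arbitrary set (Corollary \ref{cor:main}). One example is the thin Hecke group $\langle n_-(3),\omega\rangle$, for which Soares \cite{Soa} proved $\delta>0.7506$.

\item \textbf{The number of points with a given denominator:} The choice $f=1$ gives an asymptotic formula for $|\cF(q)|$, for almost every admissible $q$. Following Bourgain and Kontorovich \cite{BK10}, Zhang \cite{Zha16} showed for $\delta>593/594$ that almost every admissible integer occurs. His theorem covers more general matrix coefficients and has a power saving. It does not give an asymptotic formula or equidistribution.

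\item \textbf{Short intervals:} For $2/3<\delta\le3/4$ we prove equidistribution with $q$ in almost any interval of length $Q^{1-\delta+\eps}$ (Theorem \ref{thm:short}). This applies to the running example $\langle n_-(4),\omega\rangle$ of \cite{Lut}, where $\delta\approx0.684$.

\item \textbf{Bounded partial quotients:} The continuants over a finite alphabet of dimension $\delta>3/4$ form a positive proportion of the integers (Theorem \ref{thm:zaremba}). Bourgain and Kontorovich \cite{BK14} proved this for $\delta>0.9839\ldots$, Frolenkov and Kan \cite{FK} for $\delta>5/6$, and Kan for $\delta>0.7807\ldots$ \cite{Kan17} and then for $\delta\ge0.7748\ldots$ \cite{Kan21}. The last is the best threshold we know of. The recent work of Shkredov \cite{Shk} and Zhang \cite{Zha26} on Zaremba's conjecture itself concerns sufficiently large alphabets.
\end{itemize}

All of these come from Theorem \ref{thm:arcs}, a mean square estimate for exponential sums. We work within the circle method of Bourgain and Kontorovich \cite{BK14}, as developed by Frolenkov and Kan \cite{FK,Kan17} and Huang \cite{Hua}. In particular, the ideas of writing a continuant as a bilinear form and of saving through congruence and angle conditions on one factor are theirs. The new ingredient is Lemma \ref{lem:key}. Rational points of $\R^2/\Z^2$ cluster along short closed geodesics, and this spoils the large sieve. We break up the clusters by cutting each word a second time, at a place that depends on the rational point.

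We expect equidistribution for a fixed denominator to hold for every $\delta>1/2$ and every large admissible $q$. We do not prove this. The range $1/2<\delta\le3/4$ and the removal of the exceptional set remain open, and we give no rate of convergence.

\section{Background}

\subsection{Counting in the orbit}

We use $\mu$ both for the Patterson-Sullivan measure on the horocycle at $\infty$ (written $\mu^{PS}$ in \cite{Lut}) and for its projection to $\T$. It is $h$-periodic and has no atoms, and we normalize it by $\mu(\T)=1$. By Sullivan \cite{Sul},
\begin{equation}\label{eq:orbit}
\#\{\gamma\in\Gamma:\|\gamma\|\le x\}\ll x^{2\delta}.
\end{equation}

\begin{theorem}[Parkkonen-Paulin]\label{thm:PP}
There is $c_\Gamma>0$ with the following property. If $\Gamma'$ is a normal subgroup of finite index, $\gamma_0\in\Gamma$ and $\varphi\in C_c(\R^2\times(0,\infty))$, then
\[
\lim_{Q\to\infty}Q^{-2\delta}\sum_{\gamma\in\Gamma'\gamma_0,\ c\ne0}\varphi\Big(\frac ac,-\frac dc,\frac{|c|}Q\Big)=\frac{c_\Gamma}{[\Gamma:\Gamma']}\int\varphi\,d\mu\,d\mu\,d(z^{2\delta}).
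\]
\end{theorem}

This is \cite[Theorem 2]{PP17} for the group $\Gamma'$, a horoball at $\infty$, and the image of that horoball under $\gamma_0$. The common perpendicular attached to $\gamma$ has length $2\log|c|$ plus a constant, and its feet lie over $a/c$ and $-d/c$. A Patterson density for $\Gamma$ is also one for $\Gamma'$. Passing to $\Gamma'$ therefore only multiplies the Bowen-Margulis mass by the index. In particular $\sum_{q\le Q}|\cF(q)|\sim c_\Gamma Q^{2\delta}$.

\subsection{The singular series}

Let $\tilde\Gamma$ be the preimage of $\Gamma$ in $\SL(2,\Z)$, and let $\tilde\Gamma_m$ be its reduction modulo $m$. Set
\[
\fS_m(q):=m\,|\tilde\Gamma_m|^{-1}\,\#\{\gamma\in\tilde\Gamma_m:c\equiv q\bmod m\}.
\]
Call $q$ \emph{admissible} if $\fS_m(q)>0$ for all $m$. By strong approximation \cite{Wei}, there is $m_0$ such that $\tilde\Gamma_m$ is the full preimage of $\tilde\Gamma_{m_0}$ whenever $m_0\mid m$. For such $m$, counting first columns gives
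\[
\fS_m(q)=\fS_{m_0}(q)\prod_{p\mid m,\ p\nmid m_0}\frac{1-p^{-1}\mathbf 1_{p\mid q}}{1-p^{-2}} .
\]
Define $\fS(q)$ by the same formula with the product taken over all $p\nmid m_0$, and put
\begin{equation}
\fm(q):=2\delta c_\Gamma\,\fS(q)\,q^{2\delta-1}.
\end{equation}
For the modular group, $\fm$ is Euler's function $\phi$. In general $\fS$ is bounded, and the admissible integers fill a union of classes modulo $m_0$ on which $\fS(q)\gg\phi(q)/q$. For $M\ge m_0$ we have
\begin{equation}\label{eq:sing}
\sum_{q\le 2Q}|\fS(q)-\fS_{M!}(q)|\ll\sum_{q\le2Q}\sum_{p>M}(p^{-2}+p^{-1}\mathbf 1_{p\mid q})\ll Q/M .
\end{equation}

\subsection{Continued fractions}

A \emph{word} is a finite, possibly empty, string $w=a_1\cdots a_n$ of positive integers. Its reversal is $\bar w$. We write
\[
[w]=[0;a_1,\dots,a_n],\qquad g_a=\sm a110,\qquad g(w)=g_{a_1}\cdots g_{a_n}.
\]
The continuant $\ct w=\ct{\bar w}$ is the upper left entry of $g(w)$, which is its largest entry. The first row and first column of $g(w)$ are the primitive vectors
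\[
\row(w)=\ct w\,(1,[\bar w]),\qquad\col(w)=\ct w\,(1,[w])^{\mathsf T}.
\]
Each of them determines $w$ up to two choices, and $g(w)$ determines $w$. We shall use without comment that
\[
\ct{uv}=\row(u)\col(v),\qquad \ct u\ct v\le\ct{uv}\le2\ct u\ct v,\qquad |[uv]-[u]|\le\ct u^{-2}.
\]

A set $\cL$ of words is \emph{recognizable} if membership of $w$ in $\cL$ depends only on $\sigma(w)$, for some homomorphism $\sigma$ from words to a finite monoid. Let $\cW$ be the set of all factors (consecutive subwords) of words in $\cL$. We say that $\cL$ has \emph{growth $\delta$} if
\begin{equation}\label{eq:growth}
\#\{w\in\cW:\ct w\le x\}\ll x^{2\delta}\qquad(x>0).
\end{equation}

\section{Preliminary Results}

\subsection{Denominators in a fixed progression}

For intervals $I,J\subset\T$ let
\[
\rho(q)=\rho_{I,J}(q):=\#\{r\in\cF(q):r\in I,\ r^*\in J\}.
\]

\begin{proposition}\label{prop:major}
For fixed $m$ and $n$, and $V\in C_c(0,\infty)$,
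\[
\lim_{Q\to\infty}Q^{-2\delta}\sum_{q\equiv n\bmod m}V(q/Q)\rho(q)=c_\Gamma\,\mu(I)\mu(J)\,\frac{\fS_m(n)}m\int V\,d(z^{2\delta}).
\]
\end{proposition}

\begin{proof}
Replacing $m$ by a multiple, assume $m\ge3$. The kernel $\Lambda$ of $\tilde\Gamma\to\tilde\Gamma_m$ then maps isomorphically to a subgroup $\Gamma'$ of index $|\tilde\Gamma_m|/2$ in $\Gamma$. Farey points correspond to the elements of $\tilde\Gamma$ with $c>0$ and $a/c,\,-d/c\in[0,h)$. So the proposition follows from Theorem \ref{thm:PP} once we show that the two signs of $c$ are equally frequent in each coset of $\Lambda$. That is, we need
\begin{equation}\label{eq:odd}
\sum_{\gamma\in\Lambda\gamma_0}F(\gamma)=o(Q^{2\delta}),\qquad\text{where } F\sm abcd=\operatorname{sgn}(c)\,\varphi\Big(\frac ac,-\frac dc,\frac{|c|}Q\Big).
\end{equation}

We use the thickening argument of \cite{EM}. Let $\psi$ be a smooth probability density on $\SL(2,\R)$ supported within $\eps$ of the identity. Matrices in the support of $F$ have entries $O(Q)$ and $|c|\asymp Q$. Multiplication on either side by an element of $\operatorname{supp}\psi$, or its inverse, changes these entries by $O(\eps Q)$. By \eqref{eq:orbit} and the uniform continuity of $\varphi$, the sum in \eqref{eq:odd} is therefore within $o_{\eps\to0}(1)Q^{2\delta}$ of
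\[
\sum_{\gamma\in\Lambda\gamma_0}\iint F(g_1^{-1}\gamma g_2)\psi(g_1)\psi(g_2)\,dg_1dg_2=\int F(g)\int_{\Lambda\backslash\SL(2,\R)}\Psi_1(x)\Psi_2(xg)\,dx\,dg.
\]
Here $\Psi_1(x)=\sum_{\lambda\in\Lambda}\psi(\lambda x)$ and $\Psi_2(x)=\sum_{\lambda\in\Lambda}\psi(\gamma_0^{-1}\lambda x)$.

Since $F(-g)=-F(g)$, we may replace $\Psi_1$ and $\Psi_2$ by their odd parts. A unitary representation of $\SL(2,\R)$ in which $-1$ acts as $-1$ is tempered, because the trivial representation and the complementary series are even. The inner integral is then $O_\eps(\|g\|^{-1}\log(2\|g\|))$ by \cite{CHH}. The support of $F$ has volume $O(Q^2)$, so the whole expression is $O_\eps(Q\log Q)$. As $\delta>1/2$, this proves \eqref{eq:odd}.
\end{proof}

\subsection{Coding of the Farey points}

\begin{proposition}\label{prop:coding}
Suppose $I$ and $J$ have rational endpoints and each lies between two consecutive integers. Then there is a recognizable set $\cL$ of growth $\delta$ with $\rho(q)=\#\{w\in\cL:\ct w=q\}$ for all $q\ge2$.
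\end{proposition}

\begin{proof}
Let $I\subset[a_0,a_0+1]$ and $J\subset[-j-1,-j]$ with $0\le a_0,j<h$. A fraction in $I$ with denominator $q\ge2$ is uniquely of the form $r=a_0+[w]$ with $w$ of odd length, and $q=\ct w$. The matrices of $\PSL(2,\Z)$ sending $\infty$ to $r$ are the $g_{a_0}g(w)n_-(i)$ with $i\in\Z$. For these, $-d/c=-i-[\bar w]$. Hence $\rho(q)$ counts the words with $\ct w=q$ in
\[
\cL_0:=\{w:g_{a_0}g(w)n_-(j)\in\Gamma\}
\]
which also satisfy $a_0+[w]\in I$ and $-j-[\bar w]\in J$. These last two conditions are recognizable. Indeed they depend on boundedly many letters at the two ends of $w$, and all large letters act alike. It remains to treat $\cL_0$.

The group $\PGL(2,\Z)$ acts on the tree dual to the Farey tessellation, with finite edge stabilizers. Let $e$ be the edge dual to the geodesic from $0$ to $\infty$. Choose a finite subtree $\Sigma$ containing $e$, the edge $n_-(-j)e$, and the images of $e$ under generators of $\Gamma$. Then $\Gamma\Sigma$ is connected.

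If $w\in\cL_0$, then $\Gamma\Sigma$ contains $g_{a_0}g(w)e$, and hence the segment joining this edge to $e$. For every prefix $w'$ of $w$, the edge $g_{a_0}g(w')e$ lies on that segment. Thus all the cosets $\Gamma g_{a_0}g(w')$ belong to one finite set $D\subset\Gamma\backslash\PGL(2,\Z)$.

Let the letter $a$ act on $D\cup\{*\}$ by right multiplication by $g_a$, where $*$ is an absorbing state entered on leaving $D$. This defines a homomorphism to a finite monoid which recognizes $\cL_0$. Moreover, every factor $y$ of a word of $\cL_0$ has $g(y)\in d^{-1}\Gamma d'$, with $d$ and $d'$ among representatives of $D$. So \eqref{eq:growth} follows from \eqref{eq:orbit}.
\end{proof}

\subsection{Blocks}

We need an additive substitute for $\log\ct w$. We also need to discard words with a long cusp excursion near either end.

Fix a small $\eps>0$ and put $B=2^{\lceil2/\eps\rceil}$. A \emph{block} is a word $b$ with $\ct b\ge B$ whose proper suffixes all have continuant less than $B$. Reading from the right, every word is uniquely $w=b_0b_1\cdots b_n$, where $b_1,\dots,b_n$ are blocks and $\ct{b_0}<B$. Set $\ell(w)=\sum_{i\ge1}\lfloor\log_2\ct{b_i}\rfloor$. Since $2n\le\eps\ell(w)$,
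\begin{equation}\label{eq:ell}
2^{\ell(w)}\le\ct w\le2B\,2^{(1+\eps)\ell(w)}.
\end{equation}
Given $A>0$, call $w$ \emph{good} if for every $i\ge1$
\begin{equation}\label{eq:good}
\ell(b_i)\le A+\eps\min\{\ell(b_1\cdots b_{i-1}),\ \ell(b_{i+1}\cdots b_n)\}.
\end{equation}
Each letter $a$ of a good word $w'aw''$ satisfies
\begin{equation}\label{eq:letter}
a\ll_{A,\eps}\min\{\ct{w'},\ct{w''}\}^{\eps}.
\end{equation}

\begin{lemma}\label{lem:bad}
Let $\cL$ have growth $\delta>1/2$. The number of $w\in\cL$ with $\ct w\le Q$ which are not good is $O_{\cL,\eps}(2^{-(2\delta-1)A}Q^{2\delta})$.
\end{lemma}

\begin{proof}
A block is one letter followed by one of finitely many words. Hence the sum of $\ct b^{-2\delta}$ over blocks with $\ct b>x$ is $O_\eps(x^{1-2\delta})$.

By \eqref{eq:ell}, a word which is not good has the form $yby'$ or $y'by$ with $\ct b\gg_\eps2^A\ct y^{\eps/2}$. For given $y$ and $b$ there are $O((Q/\ct y\ct b)^{2\delta})$ choices of $y'$. The total is
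\[
\ll2^{-(2\delta-1)A}Q^{2\delta}\sum_{y\in\cW}\ct y^{-2\delta-(2\delta-1)\eps/2},
\]
and the series converges by \eqref{eq:growth}.
\end{proof}

\section{Exponential Sums over Continuants}

\subsection{Statement}

Write $e(x)=e^{2\pi ix}$. For $R,K\in\{1,2,4,\dots\}$ let $\fM(R,K)\subset\R/\Z$ consist of the points $a/q+\beta$ with
\[
\gcd(a,q)=1,\qquad R\le q<2R,\qquad K/2<Q|\beta|\le K,
\]
where the lower bound on $|\beta|$ is omitted if $K=1$. By Dirichlet's theorem, the sets with $RK\le2Q^{1/2}$ cover $\R/\Z$.

\begin{theorem}\label{thm:arcs}
Let $\cL$ be recognizable of growth $\delta\in(1/2,1]$, and let $\kappa,\vartheta>0$. There is a subset $\cL'\subset\cL$ which omits at most $\vartheta Q^{2\delta}$ words with $\ct w\le Q$, for every $Q$, and has the following property. For $W\in C_c^\infty(0,\infty)$ put
\[
S(\theta)=\sum_{w\in\cL'}W(\ct w/Q)\,e(\theta\ct w).
\]
Then
\begin{align}
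\int_{\fM(R,K)}|S|^2&\ll Q^{4\delta-1}(RK)^{3-4\delta+\kappa}&&\text{if }RK\le2Q^{1/2},\label{eq:arcs1}\\
\int_{\fM(1,K)}|S|^2&\ll Q^{4\delta-1}K^\kappa\big(K^{2-3\delta}+K^2Q^{-2\delta}\big)&&\text{if }K\le Q^{3/4}.\label{eq:arcs2}
\end{align}
The implied constants depend only on $\cL,\kappa,\vartheta$ and $W$.
\end{theorem}

\subsection{Proof}

Take $\eps$ small in terms of $\kappa$. Let $\cL'$ be the set of good words in $\cL$, with $A$ so large that Lemma \ref{lem:bad} gives the first assertion. Put
\[
N=RK,\qquad Y=\begin{cases}N^{3/2}&\text{for \eqref{eq:arcs1}},\\ K&\text{for \eqref{eq:arcs2}, where }R=1,\end{cases}\qquad X=Q/Y .
\]
In both cases $Y\ll Q^{3/4}$. Since $|S|\ll Q^{2\delta}$ and $\fM(R,K)$ has measure $O(N^2/Q)$, we may assume that $N$ is large.

We write $x\lesssim y$ if $x\ll N^{C\eps}y$ for an absolute constant $C$, and $x\approx y$ if $x\lesssim y\lesssim x$. The distance from $x$ to $\Z$ is $\|x\|$. Points of $\R^2/\Z^2$ are row vectors.

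We use two standard facts. Let $F$ be a trigonometric polynomial on $\R^2/\Z^2$ with frequencies of size $\lesssim1/s$, where $s<1$. Then $F=F*\chi$ for a rapidly decaying bump $\chi$ at scale $\approx s$, so $|F|^2\ll|F|^2*|\chi|$. Consequently, for every point $\zeta$ and every positive measure $\nu$,
\begin{align}
|F(\zeta)|^2&\lesssim s^{-2}\int_{|\eta|\lesssim s}|F(\zeta+\eta)|^2d\eta+N^{-20}\sup|F|^2,\label{eq:const}\\
\int|F|^2d\nu&\lesssim s^{-2}\,\sup_{\mathcal B}\nu(\mathcal B)\int|F(\zeta)|^2d\zeta.\label{eq:sieve}
\end{align}
In \eqref{eq:sieve}, which is a form of the large sieve, $\mathcal B$ runs over the discs of radius $s$.

\step{1} \emph{The first cut.} A word $w$ contributing to $S$ has $\ct w\asymp Q$, so $\ell(w)\ge\log_2Y$ by \eqref{eq:ell}. Write $w=uv$, where $v$ is the shortest suffix made of blocks with $\ell(v)\ge\log_2Y$. By \eqref{eq:good}, every block of $v$ has continuant $\lesssim1$. Hence $\ct v\approx Y$ and $\ct u\approx X$.

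Sort the pairs $(u,v)$ by the values of
\[
\ell(v),\qquad\min\{\ell(u),\ell(v)\},\qquad\sigma(u),\qquad\sigma(v).
\]
There are $O(\log^2N)$ classes. Once these values are fixed, membership in $\cL$ is decided, and each condition \eqref{eq:good} involves only $u$ or only $v$. So each class is a product $\cU\times\cV$ of subsets of $\cW$, and we may restrict $\cU$ to $\ct u\approx X$. We have $|\cU|\lesssim X^{2\delta}$ and $|\cV|\lesssim Y^{2\delta}$.

The set $\cV$ splits in the same way. By a \emph{head} we mean an initial string of blocks $y$ of a word in $\cV$. Its \emph{type} is $\tau=(\ell(y),\sigma(y))$, and there are $O(\log N)$ types. Since $\ell(v)$ is fixed on $\cV$, the conditions on the blocks of $y$ involve $y$ alone. The conditions on the rest of the word involve $y$ only through $\tau$. Therefore
\[
\cV_\tau:=\{z:yz\in\cV\}
\]
depends only on $\tau$. We write
\[
\hat V(\zeta)=\sum_{v\in\cV}e(\zeta\col(v)),\qquad\hat V_\tau(\zeta)=\sum_{z\in\cV_\tau}e(\zeta\col(z)).
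\]

\step{2} \emph{Removing the weight.} Insert $W(x)=\int\hat W(t)e(tx)\,dt$. The contribution of one class to $S(\theta)$ becomes $\int\hat W(t)S_0(\theta+t/Q)\,dt$, where
\[
S_0(\theta)=\sum_{u\in\cU}\hat V(\theta\row(u)).
\]
The range $|t|>N^\eps$ contributes $O(N^{-10}Q^{2\delta})$, which is negligible. It therefore suffices to bound
\[
\mathcal I:=\sum_{a/q}\int_{\mathfrak B}|S_0(a/q+\beta)|^2d\beta.
\]
Here $a/q$ runs over the reduced fractions modulo $1$ with $R\le q<2R$. The set $\mathfrak B$ is defined by $|\beta|\le2N^\eps K/Q$ and, if $K\ge4N^\eps$, by the further condition $|\beta|\ge K/4Q$.

\step{3} \emph{Two counting lemmas.} Let $\Xi$ be the set of points of $\R^2/\Z^2$ whose order lies in $[R,2R)$. For $\xi\in\Xi$ of order $q$, the lattice
\[
L_\xi:=\{k\in\Z^2:\det(k,\xi)\in\Z\}
\]
has index $q$ in $\Z^2$.

\begin{lemma}\label{lem:sector}
Let $I$ be an interval of length $\lambda$. The number of $y\in\cW$ with $\ct y\lesssim Z$, all letters $\lesssim1$, and $[y]\in I$ is $\lesssim(1+Z^2\lambda)^\delta$. The same holds with $[\bar y]$ in place of $[y]$.
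\end{lemma}

\begin{proof}
We may assume $\lambda<1$. Write $y=y_1y_2$, where $y_1$ is the shortest prefix with $\ct{y_1}\ge\lambda^{-1/2}$, or $y_1=y$ if there is none. Then $[y_1]$ has denominator $\lesssim\lambda^{-1/2}$ and lies within $\lambda$ of $I$. This leaves $\lesssim1$ choices for $y_1$. Either $y_2$ is empty or $\ct{y_2}\lesssim Z\lambda^{1/2}$, so \eqref{eq:growth} gives the bound. For the second statement, read from the right.
\end{proof}

\begin{lemma}\label{lem:prefix}
Let $\xi\in\Xi$ and let $I$ be an interval of length $\lesssim1/K$. The number of $u\in\cU$ with $\row(u)\in L_\xi$ and $[\bar u]\in I$ is $\lesssim(1+X^2/N)^\delta$.
\end{lemma}

\begin{proof}
Write $u=u_1u_2u_3$ as follows. The word $u_3$ is the shortest suffix with $\ct{u_3}\ge K^{1/2}$, or all of $u$ if there is none. The word $u_1$ is the longest prefix of the remainder with $\ct{u_1}^2<R$, or empty if there is none.

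By \eqref{eq:letter}, the first letters of $u_2$ and $u_3$ are $\lesssim1$. So $\ct{u_3}\lesssim K^{1/2}$, and as in the last proof there are $\lesssim1$ choices for $u_3$. If $u_2$ is not empty, then $\ct{u_1}\gtrsim R^{1/2}$ and $\ct{u_2}\lesssim X/N^{1/2}$. This gives $\lesssim(1+X^2/N)^\delta$ choices for $u_2$.

Finally, $\row(u_1)$ lies in the lattice $L_\xi\,g(u_2u_3)^{-1}$, which has index $q\ge R$. Two candidates for $\row(u_1)$ have determinant divisible by $q$ and smaller than $R$ in absolute value. Being primitive and non-negative, they coincide.
\end{proof}

\step{4} \emph{The bilinear estimate.} Apply the Cauchy-Schwarz inequality in $u$, and then \eqref{eq:const} with $s=1/Y$. The point $\xi=(a/q)\row(u)$ has order $q$, and $u$ and $\xi$ together determine $a/q$. Also $\row(u)\in L_\xi$. Up to a negligible term, we obtain
\[
\mathcal I\lesssim X^{2\delta}Y^2\sum_{\xi\in\Xi}\int_{|\eta|\lesssim K/Y}|\hat V(\xi+\eta)|^2\,\Omega(\xi,\eta)\,d\eta,
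\]
where
\[
\Omega(\xi,\eta)=\sum_{u\in\cU,\ \row(u)\in L_\xi}\operatorname{meas}\{\beta\in\mathfrak B:|\beta\row(u)-\eta|\lesssim1/Y\}.
\]
Each of these measures is $\lesssim1/(XY)=1/Q$.

Suppose $u$ and $u'$ both contribute, with parameters $\beta$ and $\beta'$. Then $|\beta\row(u)-\beta'\row(u')|\lesssim1/Y$, and so $|\beta\det(\row(u),\row(u'))|\lesssim X/Y$. If $K\ge4N^\eps$, it follows that $|[\bar u]-[\bar u']|\lesssim1/K$. For smaller $K$ this bound is trivial. Lemma \ref{lem:prefix} now gives $\Omega\lesssim Q^{-1}(1+X^2/N)^\delta$.

\begin{lemma}\label{lem:key}
We have
\[
\mathcal E:=\sum_{\xi\in\Xi}\int_{|\eta|\lesssim K/Y}|\hat V(\xi+\eta)|^2d\eta\lesssim Y^{2\delta}.
\]
\end{lemma}

Granting this lemma,
\begin{equation}\label{eq:final}
\mathcal I\lesssim Q^{4\delta-1}\,Y^{2-2\delta}\,(N^{-\delta}+X^{-2\delta}).
\end{equation}
If $Y=N^{3/2}$ and $N\le2Q^{1/2}$, then $X^2\gg N$, and \eqref{eq:arcs1} follows. If $Y=K=N$, we get \eqref{eq:arcs2}.

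It remains to prove Lemma \ref{lem:key}. When $R=1$ and $Y=K$ we have $\Xi=\{0\}$, and the lemma follows from Parseval's identity. From now on $Y=N^{3/2}$.

\step{5} \emph{Clusters of rational points.} For $\xi\in\Xi$ choose a shortest non-zero vector $k(\xi)\in L_\xi$. We claim that
\begin{equation}\label{eq:cluster}
\#\{\xi'\in\Xi:|\xi'-\xi|\lesssim K/Y\}\lesssim1+\frac{(R/K)^{1/2}}{|k(\xi)|}.
\end{equation}
Choose nearby lifts $\xi=b/q$ and $\xi'=b'/q'$ in lowest terms, with $b,b'\in\Z^2$. The vector $qb'-q'b$ lies in $L_\xi$ and has length $\lesssim R^2K/Y=(R/K)^{1/2}$. It determines $q'$ modulo $q$, hence $q'$ and $\xi'$. A disc of radius $x$ contains $O(1+x/|k(\xi)|+x^2/q)$ points of $L_\xi$. This proves \eqref{eq:cluster}.

In particular, the discs around those $\xi$ with $|k(\xi)|\ge(R/K)^{1/2}$ overlap $\lesssim1$ times. By Parseval's identity these $\xi$ contribute $\lesssim|\cV|\lesssim Y^{2\delta}$ to $\mathcal E$.

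The remaining points fall into $O(\log N)$ sets
\[
\Xi_M=\{\xi\in\Xi:M\le|k(\xi)|<2M,\ |k(\xi)|<(R/K)^{1/2}\}.
\]
We fix one of them. Its discs overlap $\lesssim(R/K)^{1/2}/M$ times.

\step{6} \emph{The second cut.} Put $T=N^{1/2}$. Let $k=k(\xi)$ with $\xi\in\Xi_M$, so that $|k|<T$. Cut each $v\in\cV$ after its shortest head $y$ for which
\[
|kg(y)|\,\ct y\ge T.
\]
Such a head exists because $\ct v\ge Y>T$. As blocks have continuant $\lesssim1$, it satisfies $|kg(y)|\ct y\approx T$. Let $\mathcal P_\tau(k)$ be the set of heads of type $\tau$ obtained in this way. By Step 1,
\begin{equation}\label{eq:second}
\hat V(\zeta)=\sum_\tau\sum_{y\in\mathcal P_\tau(k)}\hat V_\tau(\zeta g(y)).
\end{equation}
At the cost of a power of $\log N$ we may fix $\tau$. Put $Z=2^{\ell(y)}$ and $P=T/Z$, and write $k'=kg(y)$. Then
\[
\ct y\approx Z\lesssim T,\qquad|k'|\approx P\lesssim MZ.
\]
Since $M\le(R/K)^{1/2}$, it follows that
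\begin{equation}\label{eq:sizes}
T\lesssim MZ^2,\qquad P^2\lesssim TM\le R.
\end{equation}
Words in $\cV_\tau$ have continuant $\lesssim Y/Z$, so $\int|\hat V_\tau|^2\lesssim(Y/Z)^{2\delta}$.

We now count the heads $y$ in two ways.

First fix $k$. The first coordinate of $kg(y)$ is $\ct y(k_1+k_2[y])$, and it is $\lesssim P$ in absolute value. This confines $[y]\in[0,1]$ to an interval of length $\lesssim P/(ZM)=T/(Z^2M)$. By Lemma \ref{lem:sector},
\begin{equation}\label{eq:count1}
|\mathcal P_\tau(k)|\lesssim(T/M)^\delta.
\end{equation}

Next fix $k'$. The second coordinate of $k=k'g(y)^{-1}$ is $\pm\ct y(k_2'-k_1'[\bar y])$, and it is $O(M)$. This confines $[\bar y]$ to an interval of length $\lesssim M/(ZP)=M/T$. By Lemma \ref{lem:sector} and \eqref{eq:sizes},
\begin{equation}\label{eq:count2}
\#\{(k,y):y\in\mathcal P_\tau(k),\ kg(y)=k'\}\lesssim(Z^2M/T)^\delta.
\end{equation}

Define a measure $\nu$ on $\R^2/\Z^2$ by
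\[
\int F\,d\nu=\sum_{\xi\in\Xi_M}\ \sum_{y\in\mathcal P_\tau(k(\xi))}\int_{|\eta|\lesssim K/Y}F\big((\xi+\eta)g(y)\big)\,d\eta .
\]
In Step 7 we show that every disc $\mathcal B$ of radius $Z/Y$ satisfies
\begin{equation}\label{eq:nu}
\nu(\mathcal B)\lesssim(Z^2M/T)^\delta(Z/Y)^2.
\end{equation}
Apply the Cauchy-Schwarz inequality to the sum over $y$ in \eqref{eq:second}, using \eqref{eq:count1}, and then apply \eqref{eq:sieve} with $s=Z/Y$. The contribution of $M$ and $\tau$ to $\mathcal E$ is
\[
\lesssim(T/M)^\delta\int|\hat V_\tau|^2d\nu\lesssim(T/M)^\delta(Z^2M/T)^\delta(Y/Z)^{2\delta}=Y^{2\delta},
\]
as Lemma \ref{lem:key} requires.

\step{7} \emph{Proof of \eqref{eq:nu}.} Consider the triples $(\xi,y,\eta)$ for which $x':=(\xi+\eta)g(y)$ lies in $\mathcal B$. Write $k=k(\xi)$ and $k'=kg(y)$. Since $\det g(y)=\pm1$ and $k\in L_\xi$,
\begin{equation}\label{eq:strip}
\|\det(k',x')\|=\|\det(k,\eta)\|\lesssim MK/Y.
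\end{equation}

We first show that only $\lesssim1$ vectors $k'$ occur. Fix one triple $(\xi_0,y_0,\eta_0)$, and put $\xi_0'=\xi_0g(y_0)$ and $k_0'=k(\xi_0)g(y_0)$. The point $\xi_0'$ has order $q_0\asymp R$. The vector $k_0'$ is a primitive element of the lattice $L_{\xi_0'}=L_{\xi_0}g(y_0)$, and has length $\approx P$.

Every point of $\mathcal B$ is within $\lesssim ZK/Y$ of $\xi_0'$. So \eqref{eq:strip} gives, for each $k'$ that occurs,
\[
\|\det(k',\xi_0')\|\lesssim(M+PZ)K/Y\ll TK/Y=1/R.
\]
Since $\det(k',\xi_0')\in q_0^{-1}\Z$, the vector $k'$ lies in one of $\lesssim1$ cosets of $L_{\xi_0'}$. Each coset is a union of progressions with step $k_0'$, on parallel lines at distance $q_0/|k_0'|$ from one another. By \eqref{eq:sizes}, it contains $\lesssim1+P^2/R\lesssim1$ vectors of length $\lesssim P$. This proves the claim.

By \eqref{eq:count2}, only $\lesssim(Z^2M/T)^\delta$ pairs $(k,y)$ occur. Fix one of them. The map $x\mapsto xg(y)$ preserves Lebesgue measure on $\R^2/\Z^2$, and the discs around the points $\xi$ overlap $\lesssim(R/K)^{1/2}/M$ times.

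On $\mathcal B$ the function $\det(k',\cdot)$ varies by $\lesssim PZ/Y=1/N$. So \eqref{eq:strip} confines $x'$ to $O(1)$ strips of width $\lesssim MK/(YP)$ and length $O(Z/Y)$. The pair $(k,y)$ therefore contributes
\[
\lesssim\frac{(R/K)^{1/2}}M\cdot\frac{MK}{YP}\cdot\frac ZY=\frac T{YP}\cdot\frac ZY=\Big(\frac ZY\Big)^2
\]
to $\nu(\mathcal B)$. This proves \eqref{eq:nu}, and with it Lemma \ref{lem:key} and Theorem \ref{thm:arcs}.\qed

\begin{remark}
The threshold $3/4$ comes from \eqref{eq:final}. The saving $N^{-\delta}$ of Lemma \ref{lem:prefix} has to beat the factor $Y^{2-2\delta}=N^{3-3\delta}$, which measures how sparse $\cV$ is among integer vectors of the same size.
\end{remark}

\section{Equidistribution for a Fixed Denominator}

\subsection{Statement}

\begin{theorem}\label{thm:main}
Let $\Gamma<\PSL(2,\Z)$ be finitely generated, with a cusp at $\infty$ and critical exponent $\delta>3/4$. For every continuous $f:\T^2\to\mathbb C$,
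\begin{equation}\label{eq:main}
\lim_{Q\to\infty}Q^{-2\delta}\sum_{q\le Q}\Big|\sum_{r\in\cF(q)}f(r,r^*)-\fm(q)\iint f\,d\mu\,d\mu\Big|=0.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:main}
Let $\Gamma$ be as in Theorem \ref{thm:main}. In both parts, $f$ denotes a bounded continuous function on $\T\times\Gamma\backslash G$.
\begin{enumerate}
\item[(a)] There is a set $E\subset\N$ of density zero, depending only on $\Gamma$, with the following property. As $q\to\infty$ through admissible integers outside $E$, we have $|\cF(q)|\sim\fm(q)$ and, for every $f$ and every $s\in\R$,
\[
\frac1{|\cF(q)|}\sum_{r\in\cF(q)}f\big(r,\Gamma n_-(r)\Phi^{-s-2\log q}\big)\to\iint f\big(x,\Gamma n_-(y)\Phi^s\omega\big)\,d\mu(x)\,d\mu(y).
\]
\item[(b)] Fix $f$ and $s\in\R$, and let $t=s+2\log Q$. Uniformly over all sets $\mathcal D\subset\{1,\dots,\lfloor Q\rfloor\}$,
\begin{multline*}
\sum_{q\in\mathcal D}\sum_{r\in\cF(q)}f\big(r,\Gamma n_-(r)\Phi^{-t}\big)\\
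=\sum_{q\in\mathcal D}\fm(q)\iint f\big(x,\Gamma n_-(y)\Phi^{t-2\log q}\omega\big)\,d\mu(x)\,d\mu(y)+o(Q^{2\delta}).
\end{multline*}
\end{enumerate}
\end{corollary}

\begin{remark}
The singular series has mean $1$. So when $\mathcal D$ contains all $q\le Q$, the main term in (b) is
\[
c_\Gamma Q^{2\delta}\int_s^\infty\delta e^{-\delta(z-s)}\iint f\big(x,\Gamma n_-(y)\Phi^z\omega\big)\,d\mu(x)\,d\mu(y)\,dz+o(Q^{2\delta}).
\]
This is the averaged equidistribution theorem of \cite{Lut,PP22}, in our coordinates.
\end{remark}

\subsection{Proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\step{1} Both $|\cF(q)|$ and $\fm(q)$ sum to $O(Q^{2\delta})$ over $q\le Q$. By uniform approximation, we may therefore take $f$ to be the indicator function of a rectangle $I\times J$ as in Proposition \ref{prop:coding}. For the same reason it is enough to treat the range $Q\le q\le2Q$. We write $\|\cdot\|_*$ for the $\ell^1$ norm on this range.

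Fix $\vartheta>0$ and put $\kappa=(4\delta-3)/3$. Apply Theorem \ref{thm:arcs} to the set $\cL$ of Proposition \ref{prop:coding}. Take $W$ with $0\le W\le1$, equal to $1$ on $[1/2,3]$ and supported in $[1/4,4]$. Define functions on $\Z$ by
\[
F(n)=W(n/Q)\rho(n),\qquad F'(n)=W(n/Q)\,\#\{w\in\cL':\ct w=n\}.
\]
Then $S(\theta)=\sum_nF'(n)e(n\theta)$, and
\begin{equation}\label{eq:FF}
\|F-F'\|_{\ell^1}\ll\vartheta Q^{2\delta}.
\end{equation}

\step{2} Fix a Schwartz function $\psi$ whose Fourier transform takes values in $[0,1]$, equals $1$ on $[-1,1]$, and vanishes outside $[-2,2]$. Let $M\ge m_0$ be an integer, put $m=M!$, and define
\[
p(n)=m\,\frac MQ\,\psi\Big(\frac{Mn}Q\Big)\mathbf 1_{m\mid n}.
\]
For large $Q$ we have $\|p\|_{\ell^1}\ll1$, with a constant independent of $M$. By Poisson summation,
\[
\sum_np(n)e(n\theta)=\sum_{j\in\Z}\hat\psi\Big(\frac QM\Big(\frac jm-\theta\Big)\Big).
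\]
For large $Q$ this function takes values in $[0,1]$, and it equals $1$ on $\fM(R,K)$ whenever $RK\le M/2$. Parseval's identity and \eqref{eq:arcs1} give
\[
\|F'-p*F'\|_{\ell^2}^2\ll_\vartheta Q^{4\delta-1}\sum_{RK>M/2}(RK)^{-2\kappa}\ll Q^{4\delta-1}M^{-\kappa}.
\]
With the Cauchy-Schwarz inequality and \eqref{eq:FF}, we conclude that
\begin{equation}\label{eq:minor}
\|F-p*F\|_*\le\big(O(\vartheta)+O_\vartheta(M^{-\kappa/2})\big)Q^{2\delta}.
\end{equation}

\step{3} Fix $M$ and let $Q\to\infty$. For $Q\le q\le2Q$, Proposition \ref{prop:major} gives
\begin{equation}\label{eq:majorterm}
\frac{p*F(q)}{Q^{2\delta-1}}=c_\Gamma\,\mu(I)\mu(J)\,\fS_m(q)\int M\psi\Big(M\Big(\frac qQ-z\Big)\Big)W(z)\,d(z^{2\delta})+o(1).
\end{equation}
The error is uniform in $q$, because there are finitely many residue classes and the test functions form a compact family. As $M\to\infty$, the integral tends uniformly to $2\delta(q/Q)^{2\delta-1}$.

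Combining this with \eqref{eq:sing} and \eqref{eq:minor}, we find
\[
\limsup_{Q\to\infty}Q^{-2\delta}\big\|\rho-\mu(I)\mu(J)\,\fm\big\|_*\le O(\vartheta)+O_\vartheta(M^{-\kappa/2})+o_{M\to\infty}(1).
\]
Let $M\to\infty$ and then $\vartheta\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(a) By \eqref{eq:main}, the summand there, divided by $q^{2\delta-1}$, tends to $0$ in density. For admissible $q$ we have $\fS(q)\gg\phi(q)/q$, and $q/\phi(q)$ has bounded mean. So the summand divided by $\fm(q)$ also tends to $0$ in density along admissible $q$.

Apply this to a countable dense subset of $C(\T^2)$ containing the constant $1$. A diagonal argument gives a single exceptional set $E$. Outside it, $|\cF(q)|\sim\fm(q)$ and the pairs $(r,r^*)$ equidistribute with respect to $\mu\times\mu$. Now use \eqref{eq:dual}.

(b) The terms with $q<\vartheta Q$ contribute $O((\vartheta Q)^{2\delta})$ to each side. For the other terms, $t-2\log q$ stays in a compact interval. The functions $(x,y)\mapsto f(x,\Gamma n_-(y)\Phi^{t-2\log q}\omega)$ therefore lie in a compact subset of $C(\T^2)$. Apply \eqref{eq:dual} and Theorem \ref{thm:main} to a finite $\vartheta$-net of this subset, and let $\vartheta\to0$.
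\end{proof}

\section{Further Consequences of Theorem \ref{thm:arcs}}

\subsection{Denominators in short intervals}

\begin{theorem}\label{thm:short}
Suppose $2/3<\delta\le3/4$, and let $H=Q^\alpha$ with $1-\delta<\alpha<1$. For every continuous $f$ on $\T^2$,
\[
\sum_{n\le Q}\Big|\frac1H\sum_{n<q\le n+H}\ \sum_{r\in\cF(q)}f(r,r^*)-2\delta c_\Gamma\,n^{2\delta-1}\iint f\,d\mu\,d\mu\Big|=o(Q^{2\delta}).
\]
\end{theorem}

\begin{proof}
We make the same reductions as in the proof of Theorem \ref{thm:main}. After the dyadic decomposition we only have $H\asymp Q^\alpha$, which is enough. Keep the notation of that proof, but take $m=1$ in the definition of $p$. Choose $\kappa$ so small that $2-3\delta+\kappa<-\kappa$ and $(2+\kappa)(1-\alpha)<2\delta$.

Let $\chi=H^{-1}\mathbf 1_{[-H,0)}$ on $\Z$. Convolving $\chi$ with $(C/H)\psi(Cn/H)$, for $C$ large in terms of $\vartheta$, gives a function $\chi'$ with $\|\chi-\chi'\|_{\ell^1}\le\vartheta$ for large $Q$. The Fourier transform of $\chi'$ is bounded and is supported in $|\theta|\le2C/H$. By \eqref{eq:arcs2},
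\[
\|\chi'*(F'-p*F')\|_{\ell^2}^2\ll\sum_{M<K\le4CQ/H}\int_{\fM(1,K)}|S|^2\ll_\vartheta Q^{4\delta-1}\big(M^{-\kappa}+o(1)\big).
\]
Since $H=o(Q)$, we also have $\|\chi*p-p\|_{\ell^1}\to0$ for fixed $M$. Together with \eqref{eq:FF}, these bounds give
\[
\|\chi*F-p*F\|_*\le\big(O(\vartheta)+O_\vartheta(M^{-\kappa/2})+o(1)\big)Q^{2\delta}.
\]
We conclude as before from \eqref{eq:majorterm}, where now $\fS_1=1$.
\end{proof}

\subsection{Bounded partial quotients}

Let $\mathcal A\subset\N$ be finite. Let $\delta_{\mathcal A}$ be the Hausdorff dimension of the set of infinite continued fractions with partial quotients in $\mathcal A$. Let $\mathfrak D_{\mathcal A}(Q)$ be the set of continuants $\ct w\le Q$ of words with letters in $\mathcal A$.

\begin{theorem}\label{thm:zaremba}
If $\delta_{\mathcal A}>3/4$, then $|\mathfrak D_{\mathcal A}(Q)|\gg Q$. If $1/2<\delta_{\mathcal A}\le3/4$, then $|\mathfrak D_{\mathcal A}(Q)|\gg_\kappa Q^{2\delta_{\mathcal A}-1/2-\kappa}$ for every $\kappa>0$.
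\end{theorem}

\begin{proof}
Write $\delta=\delta_{\mathcal A}$. The set $\cL$ of words with letters in $\mathcal A$ is recognizable and is closed under taking factors. By Hensley \cite{Hen} (see \cite{FK} for general alphabets), it contains $\asymp x^{2\delta}$ words with $\ct w\le x$.

Choose $\vartheta$ small, and choose $W\ge0$ supported in $(0,1]$ and equal to $1$ on $[x_0,1/2]$ for a small $x_0>0$. Then $S(0)\gg Q^{2\delta}$. Summing \eqref{eq:arcs1} over $R$ and $K$ gives
\[
\int_0^1|S|^2\ll\begin{cases}Q^{4\delta-1}&\text{if }\delta>3/4,\\ Q^{2\delta+1/2+\kappa}&\text{if }\delta\le3/4.\end{cases}
\]
By Parseval's identity and the Cauchy-Schwarz inequality, $|\mathfrak D_{\mathcal A}(Q)|\ge S(0)^2/\int_0^1|S|^2$.
\end{proof}

\begin{remark}
For $\mathcal A=\{1,2\}$ we have $\delta_{\mathcal A}=0.5312\ldots$, and the theorem gives the exponent $0.562$. The exponent obtained in \cite{Kan22} is $0.555$.
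\end{remark}

\end{document}
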